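\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{times}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\eps}{\epsilon}
\newcommand{\bits}{\{-1,1\}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\operatorname{\mathbf{E}}}
\renewcommand{\Pr}{\operatorname{\mathbf{Pr}}}
\newcommand{\Stab}{\mathbb{S}}
\newcommand{\Maj}{\mathrm{Maj}}
\newcommand{\Inf}{\mathrm{Inf}}
\newcommand{\sgn}{\operatorname{sign}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cD}{\mathcal{D}}

\title{Majority is Stablest : Sharp and Exact}
\author{Claude}
\date{Autonomous unpublished manuscript}

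\begin{document}
\maketitle

\begin{abstract}
The Majority is Stablest Theorem bounds the noise stability of a function with influences at most $\tau$ by that of a Gaussian half-space, up to an error that vanishes with $\tau$. The best previous error was $O_\rho(\tau^{(1-\rho)/27})$. We show that for every fixed correlation $\rho$ and every fixed mean the error is $O(\tau^2)$, and we find the optimal constant. For balanced functions we prove an exact statement: if $m$ is odd and large, then majority on $m$ bits is the unique most stable function whose influences are no larger than its own. It is also the most stable balanced transitive-symmetric function of $m$ bits. This proves Kalai's conjecture on Condorcet's paradox for three alternatives, uniform preferences and every large odd electorate.
\end{abstract}

\section{Introduction}

The Majority is Stablest Theorem was conjectured in work on social choice~\cite{Kalai} and on Max-Cut~\cite{KKMO}, and was proved by Mossel, O'Donnell and Oleszkiewicz~\cite{MOO}. De, Mossel and Neeman~\cite{DMN} reproved it by induction on the dimension, and Eldan, Mikulincer and Raghavendra~\cite{EMR} reproved it by stochastic calculus. All three proofs compare a function on the cube with a Gaussian half-space, and each loses much more in this comparison than the amount by which majority differs from its Gaussian limit.

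In this paper we determine the true loss. The analysis is precise enough to show that the name of the theorem is literally correct: no error term is needed when the benchmark is majority on a large, finite number of bits.

\subsection{Low influences and noise stability}

We work with functions $f:\bits^n\to[-1,1]$ under the uniform measure. Let $D_if(x)=\frac12(f(x^{i\to1})-f(x^{i\to-1}))$. Two notions of influence are in use:
\[
\Inf_i(f)=\E|D_if|,\qquad \Inf^{(2)}_i(f)=\E(D_if)^2\le \Inf_i(f).
\]
For Boolean $f$ both equal the probability that coordinate $i$ is pivotal. For odd $m$, every influence of $\Maj_m(x)=\sgn(x_1+\dots+x_m)$ equals
\[
I_m=2^{-(m-1)}\binom{m-1}{(m-1)/2}\sim\sqrt{\frac{2}{\pi m}}.
\]

\begin{definition}
The \emph{noise stability} of $f$ is $\Stab_\rho(f)=\E[f(x)f(y)]$, where the pairs $(x_i,y_i)$ are independent, unbiased and have correlation $\rho$. For $\mu\in(-1,1)$ define $t=t(\mu)$ by $\mu=1-2\Phi(t)$, and let
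\[
\Lambda_\rho(\mu)=\E[\sgn(G_1-t)\sgn(G_2-t)],
\]
where $G_1,G_2$ are standard Gaussians with correlation $\rho$.
\end{definition}

Thus $\Lambda_\rho(0)=\frac2\pi\arcsin\rho$. In the notation of~\cite{DMN}, $\Lambda_\rho(\mu)=4J_\rho(\frac{1+\mu}2,\frac{1+\mu}2)-2\mu-1$.

\begin{theorem}[``Majority is Stablest''~\cite{MOO,DMN}]\label{thm:old}
If $0<\rho<1$ and $\max_i\Inf_i^{(2)}(f)\le\tau$ with $\tau$ small, then
\[
\Stab_\rho(f)\le\Lambda_\rho(\E f)+C(\rho)\frac{\log\log(1/\tau)}{\log(1/\tau)}.
\]
\end{theorem}

For Boolean functions the error was reduced to $C(1-\sqrt\rho)^{-1}\tau^{(1-\rho)/27}$ in~\cite{EMR}, and we know of no better bound. Majority itself exceeds the Gaussian value only by a multiple of $\tau^2$.

\paragraph{Question:} What is the correct error term, and can any function with the same influences be more stable than majority?

\paragraph{Main Result:} The error is quadratic in $\tau$, and for large $m$ no balanced function with influences at most $I_m$ is more stable than $\Maj_m$.

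\medskip
We call $f$ \emph{transitive-symmetric} if it is invariant under a transitive group of permutations of the coordinates.

\begin{theorem}[Majority is exactly stablest]\label{thm:exact}
For every $0<\rho<1$ there is $m_0(\rho)$ such that the following holds for all odd $m\ge m_0(\rho)$ and all $n$. Let $f:\bits^n\to[-1,1]$ satisfy $\E f=0$, and assume that either
\begin{itemize}
\item[(a)] $\Inf_i(f)\le I_m$ for all $i$, or
\item[(b)] $n=m$ and $f$ is transitive-symmetric.
\end{itemize}
Then $\Stab_\rho(f)\le\Stab_\rho(\Maj_m)$. Equality holds only if $f(x)=\Maj_m(\pm x_{i_1},\dots,\pm x_{i_m})$ for some distinct $i_1,\dots,i_m$ and some choice of signs.
\end{theorem}

For general means the answer is governed by
\[
\kappa(\rho,\mu)=\frac{\rho}{2\sqrt{1-\rho^2}}\;e^{\rho t^2/(1+\rho)}\Big(1-\frac{1-\rho}{1+\rho}\cdot\frac{t^2}{3}\Big),\qquad t=t(\mu).
\]

\begin{theorem}[The optimal error term]\label{thm:rate}
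Fix $0<\rho<1$ and $\mu_0<1$. Let $f:\bits^n\to[-1,1]$ have mean $\mu\in[-\mu_0,\mu_0]$.
\begin{itemize}
\item[(a)] If $\max_i\Inf_i(f)\le\tau$, then
\[
\Stab_\rho(f)\le\Lambda_\rho(\mu)+\big(\max\{\kappa(\rho,\mu),0\}+o(1)\big)\tau^2,
\]
where $o(1)\to0$ as $\tau\to0$, uniformly in $n$ and $f$.
\item[(b)] If $\max_i\Inf^{(2)}_i(f)\le\tau$, then $\Stab_\rho(f)\le\Lambda_\rho(\mu)+C(\rho,\mu_0)\,\tau^2$.
\item[(c)] If $\kappa(\rho,\mu)<0$ and $\max_i\Inf_i^{(2)}(f)\le\tau_0(\rho,\mu)$ for a suitable $\tau_0(\rho,\mu)>0$, then $\Stab_\rho(f)<\Lambda_\rho(\mu)$.
\end{itemize}
Moreover, for every $\mu$ there are Hamming balls $f$ with $\E f\to\mu$ and influences $\tau\to0$ such that $\Stab_\rho(f)\ge\Lambda_\rho(\E f)+(\kappa(\rho,\mu)-o(1))\tau^2$.
\end{theorem}

So the constant in (a) is optimal whenever it is positive. For balanced functions it equals $\rho/(2\sqrt{1-\rho^2})$. Part (c) shows that once $t^2>3(1+\rho)/(1-\rho)$, the Gaussian bound holds on the cube with no error at all.

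Two limitations should be noted. Our proofs use compactness, so they give no explicit value for $m_0$, $\tau_0$ or $C$. Also, unlike the bounds in~\cite{MOO,DMN,EMR}, ours are not claimed to be uniform as $|\mu|\to1$.

\paragraph{Related work and methods.}
A quadratic rate was recently obtained by Yu~\cite{Yu} for the first absolute moment of a Rademacher sum, with an application to the Fourier weight on level one. That problem corresponds to the limit $\rho\to0$. A different question is how close a nearly optimal function must be to a half-space. It was first treated by Mossel and Neeman~\cite{MN}, and the optimal dependence on the deficit appears in~\cite{BGH}. We use the theorem of~\cite{MN}, in qualitative form, as our starting point. In contrast to~\cite{DMN}, then, our proof relies on Gaussian results.

Near a half-space we carry out a second-variation argument. Arguments of this kind are known in Gaussian space~\cite{BBJ,Heilman}. The difficulty on the cube is that the values of a linear form may cluster on a lattice, and this effect is as large as the quantity we wish to compute. We control it with the Beurling--Selberg majorant of $|y|$ (see~\cite{Vaaler,Littmann}). The majorant touches $|y|$ along an arithmetic progression, and this is what singles out majority in the case of equality.

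\subsection{Negative correlation and Condorcet's paradox}

Suppose that $m$ voters rank three alternatives independently and uniformly, and that each of the three cyclic comparisons is decided by $f:\bits^m\to\bits$. Kalai~\cite{Kalai} showed that the outcome is a ranking with probability $\frac34-\frac34\Stab_{-1/3}(f)$. He conjectured that majority maximizes the probability of a ranking among neutral transitive-symmetric rules. (This is Conjecture~8.1 of~\cite{Kalai}, which also covers more alternatives and other distributions; see the discussion in~\cite{Keller}.) In the present setting it was proved up to an additive $o(1)$ in~\cite{MOO}. We remove this term.

\begin{corollary}\label{cor:negative}
Let $0<\rho<1$, let $m\ge m_0(\rho)$ be odd, and let $f:\bits^n\to[-1,1]$, of any mean, satisfy (a) or (b) of Theorem~\ref{thm:exact}. Then $\Stab_{-\rho}(f)\ge\Stab_{-\rho}(\Maj_m)$, with the same equality cases. In particular, for odd $m\ge m_0(1/3)$, the functions $\pm\Maj_m$ are the only transitive-symmetric rules that minimize the probability of Condorcet's paradox.
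\end{corollary}

\section{Linear forms on the cube}\label{sec:linear}

We use standard Fourier notation~\cite{ODonnell}. In particular $T_\eta$ is the noise operator, $\langle f,g\rangle=\E[fg]$, and $\Stab_\eta(f)=\langle f,T_\eta f\rangle$. For a function on $\R$ we write $\wt K(s)=\int K(y)e^{-\ii sy}dy$, and we call the support of $\wt K$ the \emph{spectrum} of $K$. The standard Gaussian density is $\phi$. The correlation $\rho\in(0,1)$ is fixed throughout, and
\[
r=1+\rho^{-1/2}>2 .
\]
Most statements concern sequences indexed by $N$, and we usually suppress the index. Positive constants $c,C$ never depend on $N$.

For a unit vector $a\in\R^n$ with nonnegative entries, set
\[
L(x)=\sum_ja_jx_j,\qquad \alpha=\max_ja_j,\qquad \beta=\Big(\sum_ja_j^4\Big)^{1/2}.
\]
Then $\sum_j a_j^3\le\beta\le\alpha\le\sqrt\beta$. The three results of this section say that $L$ behaves like a Gaussian down to scale $\beta$.

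\begin{claim}\label{clm:slab}
For every interval $J$, every $0\le\eta<1$, every $q\ge1$ and every function $G$,
\begin{equation}\label{eq:slab0}
\E\big[|T_\eta G|^q\one_{L\in J}\big]\le C(\eta)(|J|+\beta)\E|G|^q .
\end{equation}
Consequently, for every function $U$,
\begin{equation}\label{eq:slab}
\E\big[|T_{\sqrt\rho}U|^r\one_{L\in J}\big]\le C\min\{|J|+\beta,1\}\,\|U\|_2^r .
\end{equation}
\end{claim}

\begin{proof}
Let $y$ be $\eta$-correlated with $x$. Given $x$, the sum $L(y)$ has variance $1-\eta^2$, and its third absolute central moments add up to at most $C\beta$. The Berry--Esseen theorem gives $T_\eta\one_{L\in J}\le C(\eta)(|J|+\beta)$ pointwise. Since $|T_\eta G|^q\le T_\eta|G|^q$ and $T_\eta$ is self-adjoint, \eqref{eq:slab0} follows. For~\eqref{eq:slab}, take $\eta=\rho^{1/4}$ and $G=T_\eta U$, and use the hypercontractive inequality $\|T_\eta U\|_r\le\|U\|_2$.
\end{proof}

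Constants and linear forms are eigenfunctions of $T_{\sqrt\rho}$, so~\eqref{eq:slab} also holds with $T_{\sqrt\rho}U$ replaced by an affine function $\ell$ and $\|U\|_2$ by $\|\ell\|_2$.

\begin{claim}\label{clm:decay}
For every $\eps>0$ there is $c>0$ such that for $|s|\le(\pi-\eps)/\beta$ and $0\le\eta\le1$,
\[
\sum_j\sin^2(a_js)\ge cs^2\qquad\text{and}\qquad \|T_\eta e^{\ii sL}\|_\infty\le e^{-c(1-\eta^2)s^2/2}.
\]
\end{claim}

\begin{proof}
The sum of $a_j^2$ over those $j$ with $|a_js|>\pi-\eps/2$ is at most $\beta^2s^2/(\pi-\eps/2)^2$, which is bounded away from $1$. For all other $j$ we have $\sin^2(a_js)\ge c(\eps)a_j^2s^2$. This proves the first bound. The second follows from $|T_\eta e^{\ii sL}|^2=\prod_j(1-(1-\eta^2)\sin^2(a_js))$.
\end{proof}

Given $\lambda\in[0,1]$, call $K:\R\to\R$ \emph{admissible} if it is continuous, satisfies $|K(y)|\le C/(1+y^2)$, and has compact spectrum inside $(-\pi/\lambda,\pi/\lambda)$. When $\lambda=0$ this interval is all of $\R$. Let $\xi$ be a standard Gaussian vector in $\R^n$.

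\begin{lemma}\label{lem:llt}
Consider a sequence in which $t$ is bounded, $\beta\le\delta\to0$ and $\beta/\delta\to\lambda$. Let $K$ be a fixed admissible function, and put $K_\delta=\delta^{-1}K((L-t)/\delta)$.
\begin{itemize}
\item[(a)] If $\int K=0$ and $\sum_S(1+|S|)\wh G(S)^2$ is bounded, then $\E[K_\delta G]\to0$.
\item[(b)] If $\int K=1$ and $P$ is a multilinear polynomial of bounded degree and bounded $L^2$ norm, then
\[
\E[K_\delta P^2]=\phi(t)\,\E\big[P(\xi)^2\,\big|\,a\cdot\xi=t\big]+o(1).
\]
\end{itemize}
\end{lemma}

\begin{proof}
We have $K_\delta=\frac1{2\pi}\int\wt K(\delta s)e^{\ii s(L-t)}ds$. For large $N$, Claim~\ref{clm:decay} applies on the support of the integrand. Also $\|K_\delta\|_1\le C$ by Claim~\ref{clm:slab}.

(a) We have
\[
\sum_S\frac{\wh{K_\delta}(S)^2}{1+|S|}=\int_0^1\Stab_\eta(K_\delta)\,d\eta\le\|K_\delta\|_1\int_0^1\|T_\eta K_\delta\|_\infty d\eta\le C\int_0^1\!\!\int|\wt K(\delta s)|e^{-c(1-\eta^2)s^2}ds\,d\eta .
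\]
This tends to $0$ by dominated convergence, because $\wt K(0)=0$ and $\int_0^1(1-\eta^2)^{-1/2}d\eta<\infty$. Now apply Cauchy--Schwarz.

(b) We compare $\E[P(x)^2e^{\ii sL(x)}]$ with $\E[P(\xi)^2e^{\ii s\,a\cdot\xi}]$ by Lindeberg's method, replacing one coordinate at a time. Write $P=P_0+x_jP_1$ with $P_0,P_1$ independent of $x_j$. For $k=0,1,2$ we have
\[
\big|\E[x_j^ke^{\ii yx_j}]-\E[\xi_j^ke^{\ii y\xi_j}]\big|\le C|y|^{4-k}.
\]
So step $j$ costs at most $C(a_j^4s^4+a_j^3|s|^3)\|P\|_2^2+Ca_j^2s^2\Inf^{(2)}_j(P)$. The total is $O(\beta^2s^4+\beta|s|^3+\alpha^2s^2)$, which tends to $0$ for each $s$.

Both expectations are at most $Ce^{-cs^2}$ in absolute value on the relevant range. On the cube this follows from Claim~\ref{clm:decay}, since the expectation is $\E[T_{1/2}^{-1}(P^2)\,T_{1/2}e^{\ii sL}]$ and $\|T_{1/2}^{-1}(P^2)\|_2\le C$ by hypercontractivity. The Gaussian expectation is the Fourier transform of $\phi(y)\E[P(\xi)^2\mid a\cdot\xi=y]$ at $-s$, and the last factor is a polynomial in $y$ with bounded degree and coefficients. Dominated convergence and Fourier inversion finish the proof.
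\end{proof}

\section{Our second-order theorem}\label{sec:second}

This section contains the estimate from which both main theorems will be deduced.

\begin{definition}
A sequence of functions $f=f_N:\bits^{n_N}\to[-1,1]$ is \emph{competitive} if
\begin{itemize}
\item $\mu=\E f$ converges to a point of $(-1,1)$;
\item $\max_i\Inf_i^{(2)}(T_\eta f)\to0$ for every fixed $0<\eta<1$;
\item $\Stab_\rho(f)\ge\Lambda_\rho(\mu)$.
\end{itemize}
\end{definition}

After negating coordinates we may assume $\wh f(i)\ge0$ for all $i$. Let $a$ be the unit vector proportional to $(\wh f(i))_i$, and define $L,\alpha,\beta$ as in Section~\ref{sec:linear}. Let $t=t(\mu)$. The following consequence of~\cite{MN} is proved in Appendix~\ref{app:missing}.

\begin{claim}\label{clm:start}
For a competitive sequence, $\sum_i\wh f(i)^2=4\phi(t)^2+o(1)$, $\alpha\to0$, and $\E|f-\sgn(L-t)|\to0$.
\end{claim}

Let $p_\eta$ be the density of two standard Gaussians with correlation $\eta$, and put
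\[
p=p_\rho(t,t),\qquad \omega=\frac{1-\rho}{1+\rho},\qquad A=2\rho p\Big(1-\frac{\omega t^2}3\Big)=4\phi(t)^2\kappa(\rho,\mu).
\]

\begin{theorem}\label{thm:second}
Consider a competitive sequence, and let $\cD=\E\big[|f-\sgn(L-t)|\min\{|L-t|,1\}\big]$. Then:
\begin{itemize}
\item[(i)] $\Stab_\rho(f)\le\Lambda_\rho(\mu)+(A+o(1))\beta^2$.
\item[(ii)] $\cD=O(\beta^2)$.
\item[(iii)] If $\Stab_\rho(f)=\Lambda_\rho(\mu)+(A+o(1))\beta^2$, then $\cD=o(\beta^2)$, and $\Pr[(L-t)/\beta\in J]=o(\beta)$ for every compact set $J$ containing no odd integer.
\end{itemize}
\end{theorem}

It suffices to prove each assertion along some subsequence of any given subsequence, so we pass to subsequences freely. Constants may depend on $\rho$ and on the limit of $\mu$. The parameter $t$ and its continuous functions converge, and in statements about limits we use the same letters for their limiting values.

\subsection{Smoothing the half-space}

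Fix a smooth even function $\chi:\R\to[0,1]$ that equals $1$ on $[-\frac12,\frac12]$ and vanishes outside $[-1,1]$. Let
\[
\sigma(y)=\frac1\pi\int\chi(s)\frac{\sin sy}{s}\,ds .
\]
The derivative $\sigma'$ is an even Schwartz function with Fourier transform $2\chi$. Hence $\sigma-\sgn$ is odd and decays faster than any power, and
\begin{equation}\label{eq:moments}
\int(\sigma(y)-\sgn y)\,dy=0,\qquad\int y(\sigma(y)-\sgn y)\,dy=-\frac12\int y^2\sigma'(y)\,dy=0 .
\end{equation}
We will compare $f$ with the function $H$ defined by
\[
H=\sigma\Big(\frac{L-t}{\beta}\Big).\qquad\text{Let also}\qquad\psi(y)=2\Phi\Big(\frac{\rho y-t}{\sqrt{1-\rho^2}}\Big)-1,\qquad b=\psi'(t)=\frac{2\rho p}{\phi(t)} .
\]
The next two claims are calculations, and are proved in Appendices~\ref{app:H} and~\ref{app:majorant}.

\begin{claim}\label{clm:H}
Suppose that $\alpha\to0$ and that $\mu=1-2\Phi(t)$ converges in $(-1,1)$. Let $L_3=\sum_ja_j^3x_j$. Then:
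\begin{itemize}
\item[(a)] $|T_\rho H-\psi(L)|\le C(|L_3|+\beta^2)$ pointwise.
\item[(b)] $\E H=\mu+O(\beta^2)$, and the vector $(\wh H(j))_j$ is within Euclidean distance $C\alpha\beta$ of $\R a$.
\item[(c)] $\Stab_\rho(H)+2\psi(t)(\mu-\E H)=\Lambda_\rho(\mu)+\frac23\rho p(1-\omega t^2)\beta^2+o(\beta^2)$.
\end{itemize}
\end{claim}

\begin{claim}\label{clm:majorant}
For every $\lambda>0$ there is a continuous function $R_\lambda\ge0$, with $R_\lambda(y)=O(y^{-2})$, such that $|y|+R_\lambda(y)$ has spectrum in $[-\pi/\lambda,\pi/\lambda]$ and $\int R_\lambda=\lambda^2/3$. Its zeros are exactly the odd multiples of $\lambda$.
\end{claim}

Set
\[
u=f-H,\qquad\delta=\beta+\sqrt{\Stab_\rho(u)},\qquad U=\delta^{-1}T_{\sqrt\rho}u .
\]
Then $\Stab_\rho(u)=\delta^2\|U\|_2^2$ and $\|U\|_2\le1$. Claims~\ref{clm:start} and~\ref{clm:slab} give $\|u\|_2\to0$, so $\delta\to0$. We may assume that $\|U\|_2$ converges and that $\lambda_N=\beta/\delta\to\lambda\in[0,1]$. Expanding the quadratic form gives
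\begin{equation}\label{eq:expand}
\Stab_\rho(f)=\Stab_\rho(H)+2\langle u,T_\rho f\rangle-\Stab_\rho(u).
\end{equation}

\subsection{The spectral gap}

By Claim~\ref{clm:H}(b) and the choice of $a$, the function $u$ is almost orthogonal to constants and to linear forms perpendicular to $a$. We may therefore subtract such terms from $T_\rho f$ in~\eqref{eq:expand}. We choose them so as to remove the two lowest Hermite levels on the hyperplane $a\cdot\xi=t$.

Fix a large integer $d$, to be specified in Claim~\ref{clm:product}, and let $P=T_{\sqrt\rho}U^{\le d}$. Let $\xi'$ be the projection of $\xi$ onto $a^\perp$, and let $h_j$ be the orthonormal Hermite polynomials. Regarding $U^{\le d}$ as a multilinear polynomial, write
\[
U^{\le d}(\xi)=\sum_{j,l}h_j(a\cdot\xi)\,U_{j,l}(\xi'),
\]
where $U_{j,l}$ has pure Hermite degree $l$. Then $\sum_{j,l}\|U_{j,l}\|_2^2\le\|U\|_2^2$. The degree-$l$ part of $P(ta+\xi')$ is $P_l=\rho^{l/2}\sum_j\rho^{j/2}h_j(t)U_{j,l}$. Mehler's formula $\sum_j\rho^jh_j(t)^2=p/\phi(t)^2$ and Cauchy--Schwarz give
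\[
\|P_l\|_2^2\le\rho^l\frac{p}{\phi(t)^2}\sum_j\|U_{j,l}\|_2^2 .
\]
Let $\ell=P_0+P_1$. This is an affine function $\ell(x)=\ell_0+v\cdot x$ with $v\perp a$ and $\|\ell\|_2\le C\|U\|_2$. It satisfies
\begin{equation}\label{eq:gap}
\E\big[(P-\ell)(\xi)^2\,\big|\,a\cdot\xi=t\big]\le\rho^2\frac{p}{\phi(t)^2}\|U\|_2^2 .
\end{equation}
Moreover $\langle u,\ell\rangle=O(\beta^2+\alpha\beta)=o(\delta)$. So if we put
\[
g=T_\rho f-\psi(t)-\delta\ell,\qquad\Delta=\E[|g|-fg]\ge0,
\]
then~\eqref{eq:expand} and Claim~\ref{clm:H}(c) yield
\begin{equation}\label{eq:dual}
\Stab_\rho(f)=\Lambda_\rho(\mu)+\tfrac23\rho p(1-\omega t^2)\beta^2+2\E[|g|-Hg]-2\Delta-\Stab_\rho(u)+o(\delta^2).
\end{equation}

\subsection{Rescaling near the hyperplane}

It remains to estimate $\E[|g|-Hg]$. Define
\[
Y=\frac{L-t}\delta,\qquad V=T_{\sqrt\rho}U-\ell,\qquad Z=\frac Vb+\frac{T_\rho H-\psi(L)}{b\delta},\qquad\gamma_N(y)=\frac{\psi(t+\delta y)-\psi(t)}{b\delta}.
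\]
Then $g=b\delta(\gamma_N(Y)+Z)$. The function $\gamma_N$ has the sign of $y$, converges to $y$ locally uniformly, and satisfies
\begin{equation}\label{eq:gamma}
c\min\{|y|,1/\delta\}\le|\gamma_N(y)|\le C|y| .
\end{equation}
Let $\nu_N$ be $\delta^{-1}$ times the law of $(Y,Z)$. Then
\begin{equation}\label{eq:Q}
\E[|g|-Hg]=b\delta^2\int Q_N\,d\nu_N,\qquad Q_N(y,z)=|\gamma_N(y)+z|-\sigma(y/\lambda_N)(\gamma_N(y)+z).
\end{equation}

Note that $\|L_3\|_2\le\alpha\beta=o(\delta)$. By~\eqref{eq:slab} and Claim~\ref{clm:H}(a), uniformly over intervals $J$ of length $1$,
\begin{equation}\label{eq:tight}
\int_{J\times\R}(1+|z|^r)\,d\nu_N\le C,\qquad\int|z|^rd\nu_N\le\frac C\delta,\qquad\delta^{-1}\E\big[|Z-V/b|^r\one_{Y\in J}\big]\to0 .
\end{equation}
We may thus assume that $\nu_N$ converges vaguely to a measure $\nu$, which also satisfies the first bound.

Fix $\theta\in(1,2)$ with $1+\theta<r$, and let $\mathcal E(y,z)=(1+|z|)^{1+\theta}(1+|y|)^{-\theta}$. By~\eqref{eq:tight}, $\int\mathcal E\,d\nu_N$ is bounded, and the contribution from outside a large square is small uniformly in $N$. Hence integrals of continuous functions bounded by $C\mathcal E$ pass to the limit. By~\eqref{eq:gamma} and the decay of $\sigma-\sgn$,
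\begin{equation}\label{eq:envelope}
|Q_N(y,z)|+|z|\one_{|\gamma_N(y)|\le2|z|}\le C\mathcal E(y,z)+C|z|\one_{|z|\ge c/\delta}.
\end{equation}
The $\nu_N$-integral of the last term is $O(\delta^{r-2})=o(1)$.

\begin{claim}\label{clm:product}
If $d$ is large enough, there is a measure $\nu_0$ on $\R$ of total mass $\phi(t)$ such that
\begin{equation}\label{eq:product}
\int K(y)F(z)\,d\nu=\int K\,dy\int F\,d\nu_0
\end{equation}
for every admissible $K$ and every bounded Lipschitz $F$, and
\begin{equation}\label{eq:variance}
2b\int z^2d\nu_0\le\frac{1+\rho}2\lim\|U\|_2^2 .
\end{equation}
\end{claim}

\begin{proof}
Let $K^0\ge0$ be the Fej\'er kernel with integral $1$ and spectrum $[-1,1]$. Define $\nu_0$ by $\int F\,d\nu_0=\int K^0(y)F(z)\,d\nu$. By~\eqref{eq:tight}, the left side of~\eqref{eq:product} is $\lim\E[K_\delta F(V/b)]$. The function $V$ has bounded total influence $\sum_j\Inf_j^{(2)}(V)$, and hence so does $F(V/b)$. Lemma~\ref{lem:llt}(a), applied to $K-(\int K)K^0$, now gives~\eqref{eq:product}. Lemma~\ref{lem:llt}(b) for the constant polynomial gives the total mass.

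Similarly $\int z^2d\nu_0=b^{-2}\lim\E[K^0_\delta V^2]$. Write $V=(P-\ell)+T_{\sqrt\rho}U^{>d}$. For the first summand use Lemma~\ref{lem:llt}(b) and~\eqref{eq:gap}. For the second use~\eqref{eq:slab0} with $q=2$, $\eta=\rho^{1/4}$ and $G=T_\eta U^{>d}$. We obtain
\[
\E[K^0_\delta V^2]^{1/2}\le\big(\rho\sqrt{p/\phi(t)}+C\rho^{d/4}\big)\|U\|_2+o(1),
\]
with $C$ independent of $d$. Since $b\phi(t)=2\rho p$, this gives
\[
2b\int z^2d\nu_0\le(\sqrt\rho+C\rho^{d/4})^2\lim\|U\|_2^2 .
\]
Choose $d$ so that the coefficient is at most $(1+\rho)/2$.
\end{proof}

\subsection{Bounding the lattice term}

If $\lambda>0$, the measure $\nu$ need not be a product, because it may oscillate in $y$ at frequencies $\pi/\lambda$ and above. The majorant of Claim~\ref{clm:majorant} does not see these frequencies. We set $R_0=0$.

\begin{claim}\label{clm:lattice}
We have
\[
\lim\int Q_N\,d\nu_N=\int z^2d\nu_0+\frac{\lambda^2}3\phi(t)-\int R_\lambda(y+z)\,d\nu .
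\]
\end{claim}

\begin{proof}
Let $Q(y,z)=|y+z|-\sigma(y/\lambda)(y+z)$, where $\sigma(y/0)$ means $\sgn y$. We have $\int(|y+z|-(y+z)\sgn y)\,dy=z^2$, so~\eqref{eq:moments} gives $\int Q(y,z)\,dy=z^2$.

Suppose that $\lambda=0$. Functions with smooth compactly supported Fourier transform are dense in the Schwartz space, so~\eqref{eq:product} shows that $\nu=dy\otimes\nu_0$. Off the $\nu$-null line $y=0$, the function $Q$ is continuous and $Q_N\to Q$ locally uniformly. With~\eqref{eq:envelope}, this gives $\int Q_Nd\nu_N\to\int Q\,d\nu=\int z^2d\nu_0$.

Suppose that $\lambda>0$. Now $Q_N\to Q$ locally uniformly, so again $\int Q_Nd\nu_N\to\int Q\,d\nu$. Put
\[
\Psi(y,z)=Q(y,z)+R_\lambda(y+z).
\]
This function is continuous, and is $O((1+y^2)^{-1})$ locally uniformly in $z$. For each $z$, the function $\Psi(\cdot,z)$ has spectrum in $[-\pi/\lambda,\pi/\lambda]$ and integral $z^2+\lambda^2/3$. Identity~\eqref{eq:product} holds for $K=\Psi(\cdot,z)$: apply it to the admissible function $K(sy)$ and let $s\uparrow1$.

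Let $F$ be Lipschitz with compact support. Approximate $\Psi(y,z)F(z)$ by sums $\sum_j\Psi(y,z_j)F_j(z)F(z)$, where $(F_j)$ is a fine Lipschitz partition of unity and $z_j$ lies in the support of $F_j$. Dominated convergence gives
\[
\int\Psi(y,z)F(z)\,d\nu=\int(z^2+\lambda^2/3)F(z)\,d\nu_0 .
\]
Finally let $F\uparrow1$, using that $Q$ is $\nu$-integrable and $R_\lambda\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:second}]
We have $2b\delta^2\phi(t)\lambda^2/3=\frac43\rho p\beta^2+o(\delta^2)$ and $\frac23\rho p(1-\omega t^2)+\frac43\rho p=A$. Combining~\eqref{eq:dual}, \eqref{eq:Q}, \eqref{eq:variance} and Claim~\ref{clm:lattice}, we get
\begin{equation}\label{eq:master}
\Stab_\rho(f)\le\Lambda_\rho(\mu)+A\beta^2-\frac{1-\rho}2\Stab_\rho(u)-2\Delta-2b\delta^2\int R_\lambda(y+z)\,d\nu+o(\delta^2).
\end{equation}
The three subtracted terms are nonnegative, and $\delta^2\le2\beta^2+2\Stab_\rho(u)$. Since $\Stab_\rho(f)\ge\Lambda_\rho(\mu)$, it follows that $\delta=O(\beta)$ and $\Delta=O(\beta^2)$. This proves (i).

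For real $\gamma,z$ and $|f|\le1$, considering separately the cases $|\gamma|>2|z|$ and $|\gamma|\le2|z|$ shows that
\[
|f-\sgn\gamma|\,|\gamma|\le2\big(|\gamma+z|-f\cdot(\gamma+z)\big)+4|z|\one_{|\gamma|\le2|z|}.
\]
Together with~\eqref{eq:gamma}, this gives
\begin{equation}\label{eq:D}
\cD\le C\Delta+C\delta^2\int|z|\one_{|\gamma_N(y)|\le2|z|}\,d\nu_N .
\end{equation}
The integral is bounded by~\eqref{eq:envelope}, which proves (ii).

Under the hypothesis of (iii), all three subtracted terms in~\eqref{eq:master} are $o(\beta^2)$. Thus $\Delta=o(\beta^2)$, $\|U\|_2\to0$, $\lambda=1$ and $\int R_1(y+z)\,d\nu=0$. By~\eqref{eq:slab} and the last part of~\eqref{eq:tight}, $\nu$ is supported on the line $z=0$. So the integral in~\eqref{eq:D} tends to $0$, and $\cD=o(\beta^2)$. Finally, $\nu$ is supported on the points $(y,0)$ with $R_1(y)=0$, that is, with $y$ an odd integer. Since $\delta\sim\beta$, the last assertion follows from this and~\eqref{eq:tight}.
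\end{proof}

\section{The optimal error term}

\begin{proof}[Proof of Theorem~\ref{thm:rate}]
If one of (a), (b), (c) fails, there is a sequence of counterexamples with $\tau\to0$, and a subsequence of it is competitive. Part (c) is then immediate from Theorem~\ref{thm:second}(i), since $A$ has a negative limit.

For (a), note that $|\wh f(i)|\le\Inf_i(f)\le\tau$. By Claim~\ref{clm:start}, $\beta\le\alpha\le(1+o(1))\tau/(2\phi(t))$. Since $A=4\phi(t)^2\kappa$, Theorem~\ref{thm:second}(i) gives a contradiction.

For (b) it is enough, by the same theorem, to show that $\alpha=O(\tau)$. Say $a_1=\alpha$. For a constant $B\ge2$, let $E$ be the event $|L-\alpha x_1-t|\le B\alpha$. It has probability at most $CB\alpha$. Outside $E$, the sign of $L-t$ does not depend on $x_1$, and $|L-t|\ge(B-1)\alpha$. By Cauchy--Schwarz and Theorem~\ref{thm:second}(ii), for large $N$,
\[
c\alpha\le\wh f(1)\le\E[|D_1f|\one_E]+\E[|f-\sgn(L-t)|\one_{E^c}]\le\sqrt{CB\alpha\tau}+\frac{C\alpha}{B-1}.
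\]
The constants $c,C$ do not depend on $B$. Taking $B$ large gives $\alpha=O(\tau)$.

We turn to the lower bound. Let $f=\sgn(\sum_{i=1}^n x_i-k)$, where $k\equiv n+1\pmod 2$ and $k/\sqrt n\to t(\mu)$. Take $a_i=\beta=n^{-1/2}$ and $t=t(\E f)$. The normal approximation with continuity correction gives $t=k\beta+O(\beta^2)$, and the influences are $\tau=(2\phi(t)+o(1))\beta$. The variable $j=\sum_i x_i-k$ takes each fixed odd value with probability $(2\phi(t)+o(1))\beta$, and takes no value with probability more than $C\beta$. In terms of $j$,
\[
u=f-H=\sgn j-\sigma(j+O(\beta)),\qquad T_\rho H-\psi(t)=b\beta j+O(\beta^2(1+j^2)),
\]
where the second identity uses Claim~\ref{clm:H}(a). Therefore
\[
\langle u,T_\rho H-\psi(t)\rangle=b\phi(t)\beta^2\cdot2\sum_{j\text{ odd}}(|j|-j\sigma(j))+o(\beta^2).
\]
The function $|y|+R_1(y)-y\sigma(y)$ is integrable, has spectrum in $[-\pi,\pi]$, and has integral $1/3$. Poisson summation shows that $2\sum_{j\text{ odd}}(|j|-j\sigma(j))=1/3$. Now use $\Stab_\rho(f)\ge\Stab_\rho(H)+2\langle u,T_\rho H\rangle$ and Claim~\ref{clm:H}(c). They give $\Stab_\rho(f)\ge\Lambda_\rho(\E f)+(A-o(1))\beta^2$, as required.
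\end{proof}

\section{Majority is exactly stablest}

In this section $\mu=t=0$, so that $A=\rho/(\pi\sqrt{1-\rho^2})$. We first record how the stability of majority depends on the number of bits. The proof is in Appendix~\ref{app:missing}.

\begin{claim}\label{clm:maj}
As $m\to\infty$ through odd integers, $\Stab_\rho(\Maj_m)-\Stab_\rho(\Maj_{m+2})=(2A+o(1))/m^2$. Consequently $\Stab_\rho(\Maj_m)=\Lambda_\rho(0)+(A+o(1))/m$.
\end{claim}

Next we show that majority is a strict local maximum. For odd $k\le n$, write
\[
S=x_1+\dots+x_k,\qquad M=\sgn S,\qquad w=\min\{|S|/\sqrt k,1\}.
\]
Apply~\eqref{eq:slab} to the linear form $S/\sqrt k$, with $J$ a single point, and sum over the values $|S|\le\sqrt k$. On the remaining set use~\eqref{eq:slab} with $J=\R$. As $r>2$, we get
\begin{equation}\label{eq:weighted}
\E\big[|T_{\sqrt\rho}U|^rw^{1-r}\big]\le Ck^{(r-2)/2}\|U\|_2^r\qquad\text{for all }U .
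\end{equation}

\begin{claim}\label{clm:local}
There is $c=c(\rho)>0$ with the following property for all large odd $k$. If $f:\bits^n\to[-1,1]$ and $\cD_M:=\E[|f-M|w]\le c/k$, then $\Stab_\rho(f)\le\Stab_\rho(\Maj_k)-c\,\cD_M$.
\end{claim}

\begin{proof}
We have $T_\rho M=\Theta(S)$ for an odd function $\Theta$. If $y$ is $\rho$-correlated with $x$ and $j$ is even, then
\[
\Theta(j+1)-\Theta(j-1)=2\rho\Pr[y_2+\dots+y_k=0\mid x_2+\dots+x_k=j].
\]
This is nonnegative. For $|j|\le\sqrt k$ it is at least $c_1/\sqrt k$, by the local central limit theorem for sums of independent bits~\cite{Petrov}. Hence $M\cdot T_\rho M\ge c_2w$. The function $e=f-M$ satisfies $eM\le0$, so $\langle e,T_\rho M\rangle\le-c_2\cD_M$.

Let $U=T_{\sqrt\rho}e$. By H\"older's inequality, the bound $|e|\le2$ and~\eqref{eq:weighted},
\[
\|U\|_2^2=\langle e,T_{\sqrt\rho}U\rangle\le\E\big[|e|^{r/(r-1)}w\big]^{1-1/r}\,\E\big[|T_{\sqrt\rho}U|^rw^{1-r}\big]^{1/r}\le C\cD_M^{1-1/r}k^{1/2-1/r}\|U\|_2 .
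\]
So $\Stab_\rho(e)=\|U\|_2^2\le C\cD_M(k\cD_M)^{1-2/r}$, which is at most $c_2\cD_M$ when $k\cD_M$ is small. The claim follows from $\Stab_\rho(f)=\Stab_\rho(M)+2\langle e,T_\rho M\rangle+\Stab_\rho(e)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Consider a sequence of odd $m\to\infty$ and of balanced functions $f$ that satisfy (a) or (b) and have $\Stab_\rho(f)\ge\Stab_\rho(\Maj_m)$. We must show that eventually $f$ is a majority of $m$ signed coordinates.

In both cases
\begin{equation}\label{eq:chow}
\max_i|\wh f(i)|\le I_m .
\end{equation}
In case (b) this holds because $m|\wh f(i)|=|\E[f\sum_jx_j]|\le\E|\sum_jx_j|=mI_m$. In that case we also have $\Inf_i^{(2)}(T_\eta f)\le m^{-1}\sup_jj\eta^{2j}$. So in both cases the sequence is competitive, by Claim~\ref{clm:maj}. As before, we negate coordinates so that $\wh f(i)\ge0$.

Claim~\ref{clm:start} and~\eqref{eq:chow} give $\beta\le\alpha\le(1+o(1))m^{-1/2}$. Theorem~\ref{thm:second}(i) and Claim~\ref{clm:maj} give $\beta^2\ge(1-o(1))/m$. Hence $\alpha\sim\beta\sim m^{-1/2}$, and the conclusions of Theorem~\ref{thm:second}(iii) hold.

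\medskip\noindent\emph{The weights are nearly equal.}
Let $K$ be the Fej\'er kernel with $\wt K(s)=\max\{1-10|s|,0\}$. By Lemma~\ref{lem:llt}(b), $\beta^{-1}\E K(L/\beta)\to\phi(0)$. The function $1+e^{\ii\pi y}$ vanishes at odd integers, so Theorem~\ref{thm:second}(iii) and Claim~\ref{clm:slab} give
\[
\frac1{2\pi}\int\wt K(\beta s-\pi)\prod_j\cos(a_js)\,ds=\beta^{-1}\E\big[K(L/\beta)e^{\ii\pi L/\beta}\big]\to-\phi(0).
\]
Let $B=\{j:a_j>\beta/2\}$ and $k=|B|\ge1$. For $|\beta s-\pi|\le0.1$ and large $m$, we have $|a_js-\pi\one_B(j)|\le1.7$ for every $j$, because $\alpha\sim\beta$. Since $|\cos y|\le e^{-y^2/2}$ for $|y|\le1.7$, it follows that
\[
\sqrt{2\pi}-o(1)\le\int_\R\exp\big(-\tfrac12|sa-\pi\one_B|^2\big)\,ds=\sqrt{2\pi}\exp\big(-\tfrac{\pi^2}2\operatorname{dist}(\one_B,\R a)^2\big).
\]
Thus $\operatorname{dist}(\one_B,\R a)\to0$, and so $|a-k^{-1/2}\one_B|=o(k^{-1/2})$. In particular $\alpha\sim k^{-1/2}$, so $k\sim m$. After relabelling so that $B=\{1,\dots,k\}$, we can write
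\[
L=S/\sqrt k+\ell,\qquad S=x_1+\dots+x_k,
\]
where $\ell$ is a linear form with $\|\ell\|_2=o(\beta)$.

\medskip\noindent\emph{The function is close to $\Maj_k$.}
Suppose that $k$ is even along a subsequence. Then $\Pr[S=0]\ge c\beta$, while~\eqref{eq:slab} for the form $S/\sqrt k$ gives $\Pr[S=0,\,|\ell|>\beta/2]=o(\beta)$. So $\Pr[|L|\le\beta/2]\ge c\beta$, contrary to Theorem~\ref{thm:second}(iii). Hence $k$ is eventually odd.

Where $|\ell|\le w/2$, we have $\sgn L=M$ and $w\le2\min\{|L|,1\}$. Elsewhere $w\le2^r|\ell|^rw^{1-r}$. By~\eqref{eq:weighted},
\[
\cD_M\le2\cD+Ck^{(r-2)/2}\|\ell\|_2^r=o(1/k).
\]
Claim~\ref{clm:local} now gives
\begin{equation}\label{eq:final}
\Stab_\rho(\Maj_m)\le\Stab_\rho(f)\le\Stab_\rho(\Maj_k)-c\,\cD_M .
\end{equation}

\medskip\noindent\emph{The number of bits is $m$.}
Claim~\ref{clm:maj} and~\eqref{eq:final} rule out $k>m$. Suppose that $k<m$. Since $k\sim m$, they give $\cD_M\le C(m-k)/m^2$. On the other hand, $I_{j+2}=\frac j{j+1}I_j$, so~\eqref{eq:chow} implies
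\[
\E\Big[|f-M|\frac{|S|}{\sqrt k}\Big]=\frac{\E[MS]-\E[fS]}{\sqrt k}\ge\sqrt k\,(I_k-I_m)\ge\frac{c(m-k)}m .
\]
By Hoeffding's inequality, the left side is at most $\cD_M\log m+o(1/m)$. So $\cD_M\ge c(m-k)/(m\log m)$, which is a contradiction for large $m$.

Therefore $k=m$. Now~\eqref{eq:final} forces $\cD_M=0$, and since $w>0$ everywhere, $f=M$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:negative}]
Let $f^{o}(x)=\frac12(f(x)-f(-x))$. This function is balanced, takes values in $[-1,1]$, and inherits (a) or (b) from $f$. Hence
\[
\Stab_{-\rho}(f)=\Stab_\rho(f-f^o)-\Stab_\rho(f^o)\ge-\Stab_\rho(\Maj_m)=\Stab_{-\rho}(\Maj_m).
\]
Equality requires that $f=f^o$ and that $f^o$ be a majority of $m$ signed coordinates. If $f$ is transitive-symmetric, all the signs must agree.
\end{proof}

\appendix

\section{Facts regarding the smoothed half-space}\label{app:H}

\begin{proof}[Proof of Claim~\ref{clm:H}]
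We start from the representations
\[
H=\frac1\pi\int\chi(\beta s)\frac{\sin(s(L-t))}s\,ds,\qquad\psi(L)=\frac1\pi\int e^{-(1-\rho^2)s^2/2}\,\frac{\sin(s(\rho L-t))}{s}\,ds .
\]
Claim~\ref{clm:decay} applies on the support of $\chi(\beta s)$. Inserting or removing this cutoff in a Gaussian integral changes it by $O(e^{-c/\beta^2})$. We also use the following telescoping bound: if $|z_j|,|z_j'|\le e^{-c\theta_j}$ with $0\le\theta_j\le2$, then
\begin{equation}\label{eq:telescope}
\Big|\prod_jz_j-\prod_jz_j'\Big|\le Ce^{-c\sum_j\theta_j}\sum_j|z_j-z_j'| .
\end{equation}

(a) Put $y_j=a_js$. Then $T_\rho e^{\ii sL}=\prod_j z_j$ with $z_j=\cos y_j+\ii\rho x_j\sin y_j$. Let
\[
z_j'=\exp\big(\ii\rho x_jy_j-\tfrac12(1-\rho^2)y_j^2+\tfrac\ii3\rho(1-\rho^2)x_jy_j^3\big).
\]
Taylor's theorem for $|y_j|\le1$, and the trivial bound otherwise, give $|z_j-z_j'|\le Cy_j^4$. By~\eqref{eq:telescope} with $\theta_j=\sin^2y_j$,
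\[
\big|T_\rho e^{\ii sL}-e^{\ii\rho sL-(1-\rho^2)s^2/2}\big|\le C(\beta^2s^4+|L_3||s|^3)e^{-cs^2}\qquad(|s|\le1/\beta).
\]
Dividing by $|s|$ and integrating proves (a).

(b) Let $\varphi(s)=\prod_j\cos(a_js)$. The function $\beta^{-2}(\varphi(s)-e^{-s^2/2})$ tends to $-s^4e^{-s^2/2}/12$ for each $s$. By~\eqref{eq:telescope} it is at most $Cs^4e^{-cs^2}$ in absolute value for $|s|\le1/\beta$. Hence
\begin{equation}\label{eq:mean}
\E H=\Big(1-\frac{\beta^2}{12}\frac{d^4}{dt^4}\Big)(1-2\Phi(t))+o(\beta^2)=\mu+\frac{\beta^2}6\phi'''(t)+o(\beta^2).
\end{equation}
Next,
\begin{equation}\label{eq:DH}
D_jH=\frac1\pi\int\chi(\beta s)\frac{\sin(a_js)}s\,e^{\ii s(L-a_jx_j-t)}\,ds .
\end{equation}
Take expectations and use $|\sin y-y\cos y|\le|y|^3/3$. This gives $\wh H(j)=c_0a_j+O(a_j^3)$, where $c_0=\frac1\pi\int\chi(\beta s)e^{-\ii st}\varphi(s)\,ds$. Since $\sum_ja_j^6\le\alpha^2\beta^2$, part (b) follows.

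(c) Let $0\le\eta\le\rho$. From $\frac d{d\eta}\Stab_\eta(H)=\sum_j\Stab_\eta(D_jH)$ and~\eqref{eq:DH},
\[
\frac d{d\eta}\Stab_\eta(H)=\frac1{\pi^2}\iint\chi(\beta s_1)\chi(\beta s_2)e^{-\ii t(s_1+s_2)}\,\Xi\;ds_1ds_2,\qquad\Xi=\sum_j\frac{\sin(a_js_1)\sin(a_js_2)}{s_1s_2}\prod_{k\ne j}z_k,
\]
where now $z_k=\cos(a_ks_1)\cos(a_ks_2)-\eta\sin(a_ks_1)\sin(a_ks_2)$. Put
\[
\Sigma=s_1^2+2\eta s_1s_2+s_2^2,\qquad\Pi_\eta(s)=s_1^4+s_2^4+4\eta s_1s_2(s_1^2+s_2^2)+6\eta^2s_1^2s_2^2 .
\]
For fixed $s$ we have $\log z_k=-a_k^2\Sigma/2-a_k^4\Pi_\eta/12+O(a_k^6)$, and therefore
\[
\beta^{-2}\big(\Xi-e^{-\Sigma/2}\big)\to e^{-\Sigma/2}\Big(\frac{s_1^2+s_2^2}3+\eta s_1s_2-\frac{\Pi_\eta(s)}{12}\Big).
\]
By Cauchy--Schwarz, $|z_k|\le\exp(-\frac{1-\rho}2(\sin^2a_ks_1+\sin^2a_ks_2))$. The same bound holds for $z_k'=e^{-a_k^2\Sigma/2}$, and $|z_k-z_k'|\le Ca_k^4|s|^4$. So by~\eqref{eq:telescope}, the left side above is dominated by $C(1+|s|^4)e^{-c|s|^2}$ on the support of the cutoffs, uniformly in $\eta$. Fourier inversion gives, with error $o(\beta^2)$ after integration over $\eta$,
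\begin{equation}\label{eq:derivative}
\frac d{d\eta}\Stab_\eta(H)\approx\Big(1-\frac{\beta^2}{12}\big(\Pi_\eta(\partial)+4\partial_1^2+4\partial_2^2+12\eta\partial_1\partial_2\big)\Big)4p_\eta(t,t).
\end{equation}

Let $\Gamma_\eta(t_1,t_2)=\E[\sgn(G_1-t_1)\sgn(G_2-t_2)]$ for $\eta$-correlated Gaussians. Since $\partial_\eta\Gamma_\eta=\partial_1\partial_2\Gamma_\eta=4p_\eta$, the right side of~\eqref{eq:derivative} is the $\eta$-derivative of $(1-\frac{\beta^2}{12}\Pi_\eta(\partial))\Gamma_\eta(t,t)$. At $\eta=0$ this expression equals $(\E H)^2+o(\beta^2)$, by~\eqref{eq:mean}. Thus
\begin{equation}\label{eq:edgeworth}
\Stab_\rho(H)=\Lambda_\rho(\mu)-\frac{\beta^2}{12}\Pi_\rho(\partial)\Gamma_\rho(t,t)+o(\beta^2).
\end{equation}
It remains to evaluate the derivatives. Let $p_1,p_{11},p_{12}$ denote the partial derivatives of $p_\rho$ at $(t,t)$. Then
\[
p_1=-\frac{t}{1+\rho}\,p,\qquad p_{11}+\rho p_{12}=\Big(\frac{t^2}{1+\rho}-1\Big)p .
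\]
Differentiate $\partial_1\Gamma_\rho(t_1,t)=-2\phi(t_1)\psi(t_1)$ three times, using $\phi(t_1)\psi'(t_1)=2\rho p_\rho(t_1,t)$. This gives
\[
\partial_1^4\Gamma_\rho(t,t)=-2\phi'''(t)\psi(t)+4\rho\big((2-t^2)p+tp_1-p_{11}\big).
\]
By symmetry,
\[
\Pi_\rho(\partial)\Gamma_\rho(t,t)=2\partial_1^4\Gamma_\rho(t,t)+32\rho p_{11}+24\rho^2p_{12}=-4\phi'''(t)\psi(t)-8\rho p(1-\omega t^2).
\]
Substitute this into~\eqref{eq:edgeworth} and add $2\psi(t)(\mu-\E H)$. By~\eqref{eq:mean} the terms containing $\phi'''$ cancel, and (c) follows.
\end{proof}

\section{Approximation by band-limited functions}\label{app:majorant}

The majorant in Claim~\ref{clm:majorant} is known~\cite{Littmann}. We verify the properties that we use.

\begin{proof}[Proof of Claim~\ref{clm:majorant}]
Define
\[
R(y)=2\Big(\frac{\cos\pi y}\pi\Big)^2\Big(1-|y|\sum_{j\ge0}\frac1{(|y|+j+\frac12)^2}\Big).
\]
For $y\neq0$ the sum is the midpoint approximation to $\int_0^\infty(|y|+x)^{-2}dx=1/|y|$. The integrand is strictly convex, so the last factor is positive, and it is $O(y^{-2})$. Thus $R\ge0$, with zeros exactly on $\mathbb Z+\frac12$. The identity $\sum_{j\in\mathbb Z+1/2}(y-j)^{-2}=\pi^2/\cos^2\pi y$ gives
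\[
|y|+R(y)=\Big(\frac{\cos\pi y}\pi\Big)^2\Big(2+y\sum_{j\in\mathbb Z+1/2}\frac{\sgn j}{(y-j)^2}\Big).
\]
Each function $\cos^2(\pi y)/(y-j)^2$ is a translated Fej\'er kernel with spectrum $[-2\pi,2\pi]$, and their signed sum converges boundedly. So $|y|+R(y)$ has spectrum in $[-2\pi,2\pi]$.

Away from the origin, the Fourier transform of $|y|$ is $-2/s^2$. Hence $\wt R(s)=2/s^2$ for $|s|\ge2\pi$. Poisson summation gives
\[
0=\sum_{j\in\mathbb Z+1/2}R(j)=\wt R(0)+2\sum_{k\ge1}\frac{2(-1)^k}{(2\pi k)^2}=\int R-\frac1{12}.
\]
Now take $R_\lambda(y)=2\lambda R(y/(2\lambda))$.
\end{proof}

\section{Remaining proofs}\label{app:missing}

We need the robust Majority is Stablest theorem, in the following form.

\begin{theorem}[{\cite[Theorem 1.10]{MN}}]\label{thm:MN}
For every $0<\rho<1$ and $\eps>0$ there is $\tau>0$ such that the following holds. If $f:\bits^n\to[-1,1]$ has $\max_i\Inf_i^{(2)}(f)\le\tau$ and $\Stab_\rho(f)\ge\Lambda_\rho(\E f)-\tau$, then $\E|f-h|\le\eps$ for some half-space $h(x)=\sgn(v\cdot x-\theta)$.
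\end{theorem}

\begin{proof}[Proof of Claim~\ref{clm:start}]
Let $\eta=\eta_N\to1$ so slowly that $\max_i\Inf_i^{(2)}(T_\eta f)\to0$. We have
\[
|\Stab_\rho(T_\eta f)-\Stab_\rho(f)|\le\sup_j\rho^j(1-\eta^{2j})\to0 .
\]
By Theorem~\ref{thm:MN}, there are half-spaces $h=\sgn(v\cdot x-\theta)$, with $|v|=1$, such that $\|T_\eta f-h\|_2\to0$. Hence $\E h=\mu+o(1)$ and $\max_i\Inf_i(h)\to0$.

We check that $\max_i|v_i|\to0$; quantitative results of this type are in~\cite{MORS}. Suppose instead that $|v_1|\ge c_0>0$ along a subsequence, and let $X=\sum_{i\ge2}v_ix_i-\theta$. Unless $x_1$ is pivotal, $|X|\ge c_0$ and $h=\sgn X$. Partition the coordinates into $O(1/\eps)$ blocks, one of which is $\{1\}$, so that each block $B$ is a singleton or has $\sum_{i\in B}v_i^2\le\eps$. Resample the blocks one at a time. A singleton changes $h$ with probability $o(1)$. Any other block changes $h$ only if $x_1$ is pivotal before or after the step, or if $X$ moves by at least $2c_0$. By the fourth moment bound, this has probability at most $o(1)+C(\sum_{i\in B}v_i^2)^2/c_0^4$. So the whole process changes $h$ with probability at most $o(1)+C\eps/c_0^4$. But this probability is $(1-\mu^2)/2+o(1)$, a contradiction for small $\eps$.

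The central limit theorem now gives $\theta=t+o(1)$ and $\E[h\,(v\cdot x)]=2\phi(t)+o(1)$. Hence $W=\sum_i\wh f(i)^2$ is at least $4\phi(t)^2-o(1)$. Since $\max_i|\wh f(i)|\to0$, we get $\alpha\to0$. A second application of the central limit theorem gives
\[
0\le\E\big[|f-\sgn(L-t)|\,|L-t|\big]=\E|L-t|-\sqrt W+t\mu=2\phi(t)-\sqrt W+o(1).
\]
So $W=4\phi(t)^2+o(1)$, and the expectation on the left tends to $0$. As $\Pr[|L-t|\le\eps]\le C(\eps+\beta)$, we conclude that $\E|f-\sgn(L-t)|\to0$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{clm:maj}]
Let $c_j=4^{-j}\binom{2j}j$ and $m=2l+1$. The formula for the Fourier coefficients of majority~\cite[Section 5.3]{ODonnell} shows that $\Maj_m$ has no weight on even levels, and that its weight on level $k=2j+1\le m$ is
\[
W_m^k=\frac mk\,c_j\,c_l\,c_{l-j}.
\]
Therefore $W_m^k\to2c_j/(\pi k)$ as $m\to\infty$, and
\[
W_m^k-W_{m+2}^k=\frac{k}{(m+1)(m-k+2)}\,W_m^k .
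\]
Since $m/(m-k+2)\le k$, dominated convergence applies to the sum over $k$ with weights $\rho^k$. The extra level $m+2$ of $\Maj_{m+2}$ contributes at most $\rho^{m+2}$. We get
\[
m^2\big(\Stab_\rho(\Maj_m)-\Stab_\rho(\Maj_{m+2})\big)\to\frac2\pi\sum_{j\ge0}c_j\rho^{2j+1}=\frac{2\rho}{\pi\sqrt{1-\rho^2}}=2A .
\]
The second assertion follows by summing the differences, because $\Stab_\rho(\Maj_m)\to\Lambda_\rho(0)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BBJ} M. Barchiesi, A. Brancolini and V. Julin. Sharp dimension free quantitative estimates for the Gaussian isoperimetric inequality. \emph{Ann. Probab.} 45, 2017.

\bibitem{BGH} R.-D. Buhai, S. Ghoshal, N. Huang, P. Kothari, E. Lee, K. Makarychev and Y. Makarychev. Optimal algorithms and hardness for Max-Cut in bounded degree graphs. arXiv:2610.27216, 2026.

\bibitem{DMN} A. De, E. Mossel and J. Neeman. Majority is Stablest: Discrete and SoS. arXiv:1211.1001, 2012.

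\bibitem{EMR} R. Eldan, D. Mikulincer and P. Raghavendra. Noise stability on the Boolean hypercube via a renormalized Brownian motion. In \emph{STOC}, 2023. arXiv:2208.06508.

\bibitem{Heilman} S. Heilman. A variational proof of robust Gaussian noise stability. Preprint, 2021.

\bibitem{Kalai} G. Kalai. A Fourier-theoretic perspective on the Condorcet paradox and Arrow's theorem. \emph{Adv. in Appl. Math.} 29, 2002.

\bibitem{Keller} N. Keller. On the probability of a rational outcome for generalized social welfare functions on three alternatives. arXiv:0905.4219, 2009.

\bibitem{KKMO} S. Khot, G. Kindler, E. Mossel and R. O'Donnell. Optimal inapproximability results for MAX-CUT and other 2-variable CSPs? \emph{SIAM J. Comput.} 37, 2007.

\bibitem{Littmann} F. Littmann. Entire majorants via Euler--Maclaurin summation. \emph{Trans. Amer. Math. Soc.} 358, 2006.

\bibitem{MORS} K. Matulef, R. O'Donnell, R. Rubinfeld and R. Servedio. Testing halfspaces. \emph{SIAM J. Comput.} 39, 2010.

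\bibitem{MN} E. Mossel and J. Neeman. Robust optimality of Gaussian noise stability. \emph{J. Eur. Math. Soc.} 17, 2015. Theorem numbers refer to arXiv:1210.4126.

\bibitem{MOO} E. Mossel, R. O'Donnell and K. Oleszkiewicz. Noise stability of functions with low influences: invariance and optimality. \emph{Ann. of Math.} 171, 2010.

\bibitem{ODonnell} R. O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.

\bibitem{Petrov} V. V. Petrov. \emph{Sums of Independent Random Variables}. Springer, 1975.

\bibitem{Vaaler} J. D. Vaaler. Some extremal functions in Fourier analysis. \emph{Bull. Amer. Math. Soc.} 12, 1985.

\bibitem{Yu} L. Yu. A sharp small-coefficient variant of Khintchine's inequality and the sharp $\pi/2$ theorem. arXiv:2608.29703, 2026.

\end{thebibliography}

\end{document}
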